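\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\LG}{\mathsf{LG}}
\newcommand{\sB}{\mathsf B}
\newcommand{\Lie}{\mathcal Lie}
\newcommand{\Ass}{\mathcal Ass}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ot}{\otimes}
\newcommand{\lon}{\longrightarrow}
\newcommand{\bu}{\bullet}

\begin{document}

\title{On the size and location of Lie graph homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kontsevich's Lie graph complex, which computes the rational cohomology of $\Out(F_n)$ and, with one hair, that of $\Aut(F_n)$. We construct a reduced model whose dimension exceeds the Euler characteristic of $\Out(F_n)$ by at most a polynomial factor. It follows that the total Betti number of each of these groups is $(n/e)^n\,n^{O(1)}$, and that all but a fraction $n^{-1/2}$ of the cohomology lies in degrees between $2n-4\log n$ and the virtual cohomological dimension.
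\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Graph complexes and their missing classes}
Kontsevich \cite{Ko} attached graph complexes to the commutative, associative and Lie operads. The commutative complex $\GC_d$ is now understood in its bottom degree \cite{Wi1,OA,Wi2,NW} and in small loop orders \cite{BW}. The Lie complex computes the rational cohomology of the outer automorphism groups $\Out(F_n)$ of free groups. This cohomology vanishes above degree $2n-3$ \cite{CuV} and in a stable range of positive degrees \cite{Ga}.

In both cases Euler characteristics show that the known classes are a negligible part of the whole \cite{Bo,BV2}. For the Lie complex, Borinsky and Vogtmann \cite[Theorem 1.1]{BV2} proved that
\begin{equation}\label{BV}
\chi_n:=\sum_j(-1)^j\dim H^j(\Out(F_n))\ \sim\ -e^{-1/4}\,\frac{(n/e)^n}{(n\log n)^2}\qquad (n\to\infty).
\end{equation}
This leaves two basic questions. How large is the cohomology really? In which degrees does it lie? The number of graphs exceeds $|\chi_n|$ by an exponential factor, so counting graphs does not answer the first question, and an Euler characteristic says nothing about the second.

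\subsection{A reduced model}
Merkulov \cite{Me} approaches $\GC_d$ by looking for smaller complexes with the same cohomology. One of his models consists of trivalent graphs with solid and dotted edges. There are no directed solid cycles, IHX relations are imposed along solid edges, and the differential changes the type of an edge. The Lie graph complex has the same shape, with all solid cycles forbidden (\S\ref{graphs}). We show that in the Lie case the search for a small model can be carried almost to its limit.

\medskip

{\bf Main Theorem 1.} {\em For every $n\geq 1$ there is an explicit complex
$$
\sB_n:\qquad \sB_{n,2n}\lon \sB_{n,2n-1}\lon\cdots\lon\sB_{n,1}
$$
with $H_r(\sB_n)\cong H^{2n-r}(\Aut(F_n))$. Here $\sB_{n,r}$ is spanned by forests of $r$ rooted trees whose $2n$ leaves are paired by dotted edges. For $n\geq2$ and every real $z>1$,
$$
\sum_r\dim \sB_{n,r}\leq C\,(n/e)^n\log n,\qquad
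\sum_r z^r\dim \sB_{n,r}\leq C_z\,(n/e)^n(n\log n)^{z-1},
$$
where the constants do not depend on $n$.}

\subsection{The size of the cohomology}
Comparison with (\ref{BV}) determines the total Betti numbers up to a polynomial factor.

\medskip

{\bf Main Theorem 2.} {\em There are constants $c,C>0$ such that for all large $n$
$$
c\,\frac{(n/e)^n}{(n\log n)^2}\ \leq\ \dim H^\bu(\Out(F_n))\ \leq\ \dim H^\bu(\Aut(F_n))\ \leq\ C\,(n/e)^n\log n .
$$}

The lower bound is (\ref{BV}), and the upper bound is new. It shows that no exponential cancellation takes place in the Euler characteristic.

\subsection{The location of the cohomology}
The parameter $z$ in Main Theorem 1 controls the degrees.

\medskip

{\bf Main Theorem 3.} {\em Let $G_n$ be $\Out(F_n)$ or $\Aut(F_n)$. For every real $K>1$ there is a constant $C_K$ such that for all large $n$
$$
\sum_{j\leq 2n-K\log n}\dim H^j(G_n)\ \leq\ C_K\, n^{K+1-K\log K}(\log n)^{K+1}\,|\chi_n| .
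$$
In particular, for all large $n$:
\begin{itemize}
\item[(i)] all but a fraction $n^{-1/2}$ of $H^\bu(G_n)$ lies in degrees $j>2n-4\log n$;
\item[(ii)] there is an odd $j$ with $2n-4\log n<j\leq 2n-3$ and
$\dim H^j(\Out(F_n))\geq |\chi_n|/(3\log n)$.
\end{itemize}}

\medskip

Thus, out of about $2n$ possible degrees, the top $4\log n$ carry almost everything. Equivalently, almost all Lie graph homology of loop order $n$ comes from graphs with at most $4\log n$ vertices.

\subsection{Earlier work}
The closest antecedent of our model is the degree theorem of Hatcher and Vogtmann \cite{HV}, which filters the space of based graphs by the valence of the base point. Proposition \ref{conc} is an algebraic counterpart of that theorem. We give it a short independent proof. For $\GC_d$ a similar role is played by Turchin's Harrison complex \cite{Tu}; see also \cite{NW}. Gaussian formulas for Euler characteristics of graph complexes go back to \cite{Ko,GK}, and the function $S$ of \S\ref{sep} already governs the asymptotics in \cite{BV1,BV2}.

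The new point is that each single term of the reduced model is an Euler characteristic. The cancellations responsible for (\ref{BV}) can therefore be carried out degree by degree, and they yield upper bounds for Betti numbers.

\subsection{Open problems}
It is natural to expect that almost all of $H^\bu(\Out(F_n))$ lies in the single degree $2n-3$. The top $\ell^2$-Betti number is nonzero \cite{GN}, and $H^{11}(\Out(F_7))\neq0$ \cite{Ba}. We do not prove this expectation, nor that $H^{2n-3}(\Out(F_n))\neq 0$ for large $n$. We also have no analogue of Main Theorems 2 and 3 for the commutative complex $\GC_d$.

\subsection{The structure of the paper}
In \S2 we recall the Lie graph complex, with coefficients at one distinguished vertex. The model $\sB_n$ is constructed in \S3. In \S4 we write its dimensions as Gaussian expectations. These are estimated in \S5, where the main theorems are proved.

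\subsection{Some notation}
All vector spaces and cohomology groups are over $\Q$, and $\log$ is the natural logarithm. The symmetric group on $m$ letters is $\bS_m$. Tensor, symmetric and exterior products of $\bS$-modules are those corresponding to the same products of Schur functors. We write $[t^a]F$ for the coefficient of $t^a$ in a series $F$, and put $\Gamma_n:=\Gamma(n+\frac12)$. By Stirling's formula, $\Gamma_n\sim\sqrt{2\pi}\,(n/e)^n$.

\section{\bf An overview of Lie graph complexes}

\subsection{Symplectic derivations}
Let $V$ be a symplectic vector space with symplectic basis $a_i,b_i$. Let $L=\bigoplus_{m\geq1}L_m$ be the free Lie algebra on $V$. Let $\fh$ be the Lie algebra of derivations of $L$ which increase word length and annihilate $\sum_i[a_i,b_i]$. The symplectic form gives an exact sequence
\begin{equation}\label{hseq}
0\lon\fh\lon V\ot L_{\geq2}\stackrel{[\ ,\ ]}{\lon}L_{\geq 3}\lon0 .
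\end{equation}
The space $\fh$ is spanned by unrooted trivalent trees with at least three leaves labelled by $V$, modulo the antisymmetry and IHX relations. The space $L$ is spanned in the same way by rooted trees with at least one leaf. Both the bracket of $\fh$ and its action on $L$ glue two trees along a pair of leaves, using the symplectic form. See \cite{Ko,CV}.

\subsection{Right modules}\label{mod}
Let $M$ be a right module over the operad $\Lie$, that is, an $\bS$-module into whose inputs Lie words can be substituted. Then $\fh$ acts on $M(V)=\bigoplus_s M(s)\ot_{\bS_s}V^{\ot s}$ by substitution. We use the following modules:
\begin{itemize}
\item[(i)] $\Lie^{\ot r}$ for $r\geq0$, and its direct summands $S^r\Lie$ and $\wedge^r\Lie$; for $r=0$ this is the unit module $\mathbf 1$;
\item[(ii)] $\Ass$, including the empty word, so that $\Ass(V)$ is the tensor algebra of $V$;
\item[(iii)] the module $I$ with $I(V)=L/[L,L]=V$, on which $\fh$ acts trivially.
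\end{itemize}

We need three standard facts. First, for a finite set $T$ the map
\begin{equation}\label{der}
\Ass(T)\lon\Lie(T\sqcup\{*\}),\qquad x_1\cdots x_m\mapsto[x_1,[\dots,[x_m,*]\dots]]
\end{equation}
is an isomorphism, compatible with substitution of Lie words into the inputs in $T$. Second, symmetrization gives the Poincar\'e--Birkhoff--Witt isomorphism of right modules
\begin{equation}\label{pbw}
\Ass\cong\bigoplus_{q\geq0}S^q\Lie .
\end{equation}
Third, a free Lie algebra has no homology above degree one. Hence the Chevalley--Eilenberg differential gives an exact sequence of right modules
\begin{equation}\label{CE}
\cdots\lon\wedge^3\Lie\lon\wedge^2\Lie\lon\Lie\lon I\lon0 .
\end{equation}

\subsection{Graphs with a hub}\label{graphs}
Let $\LG(M)$ be the limit, as $\dim V\to\infty$, of the $\mathrm{Sp}(V)$-coinvariants of the Chevalley--Eilenberg complex $\wedge^\bu\fh\ot M(V)$. Classical invariant theory describes it by graphs, exactly as in \cite{Ko,CV}. A generator of degree $k$ consists of
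\begin{itemize}
\item[(i)] $k$ ordered {\em vertices}, each decorated by an unrooted trivalent tree with at least three leaves;
\item[(ii)] one {\em hub}, decorated by an element of some $M(s)$, whose $s$ inputs we also call leaves;
\item[(iii)] a pairing of all the leaves by directed {\em dotted edges}.
\end{itemize}
A generator depends linearly on its decorations. It changes sign when two vertices are transposed or a dotted edge is reversed. The differential is a signed sum of contractions of those dotted edges which join two different vertices, or join a vertex to the hub. Dotted edges from the hub to itself are never contracted. If the trees are drawn with solid edges, then the differential makes a dotted edge solid.

The differential preserves the {\em weight}
$$
n=\#\{\text{dotted edges}\}-k .
$$
Counting leaves gives $2(n+k)\geq 3k+s$, that is, $k+s\leq 2n$. So for the modules of \S\ref{mod} the weight $n$ part $\LG_n(M)$ is finite dimensional.

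Let $\LG^c(M)$ be the span of the graphs in which every vertex is connected to the hub. Separating the component of the hub from the other components gives an isomorphism of weight graded complexes
\begin{equation}\label{split}
\LG(M)\cong\LG^c(M)\ot\LG(\mathbf 1).
\end{equation}
Note that $\LG^c(\mathbf 1)=\Q$, in degree $0$ and weight $0$.

\subsection{Automorphism groups of free groups}
Kontsevich's Lie graph complex is spanned by the connected graphs of $\LG(\mathbf 1)$, with the empty hub erased. In loop order $n\geq 2$ and degree $k$ its homology is $H^{2n-2-k}(\Out(F_n))$ \cite{Ko,CV}. The complex $\LG^c_n(I)$ is the Lie graph complex of connected graphs with $n$ loops and one hair. We use the following two results.

\subsubsection{\bf Theorem}\label{ckv} (\cite[Theorem 11.1]{CKV}, the case of one hair.) {\em For $n\geq1$ one has}
$$
H_k(\LG^c_n(I))\cong H^{2n-1-k}(\Aut(F_n)).
$$

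\subsubsection{\bf Theorem}\label{kaw} (\cite{Ka}.) {\em For $n\geq2$ the map $H^j(\Out(F_n))\to H^j(\Aut(F_n))$ is injective in every degree $j$.}

\section{\bf A reduced version of the Lie graph complex}

\subsection{Removing one tree from the hub}
In $\LG^c(\Lie^{\ot r})$ the hub carries an ordered list of $r$ rooted trees.

\subsubsection{\bf Lemma}\label{remove} {\em For $r\geq1$ there is a degree preserving quasi-isomorphism
$$
\bigoplus_{j=2}^r\LG^c_{n-1}\big(\Lie^{\ot (j-2)}\ot\Ass\ot\Lie^{\ot(r-j)}\big)\lon\LG^c_n(\Lie^{\ot r}).
$$
The left hand side is zero if $r=1$ or $n=0$.}

\begin{proof}
Decompose the right hand side, as a graded vector space, into $A\oplus A'\oplus A''$ according to the first tree of the hub:
\begin{itemize}
\item in $A$ it is a single leaf, whose dotted edge ends on another tree of the hub;
\item in $A'$ it is a single leaf, whose dotted edge ends on a vertex;
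\item in $A''$ it has at least two leaves.
\end{itemize}
Both $A$ and $A''$ are subcomplexes.

Consider the component $A'\to A''$ of the differential. Its only term is the contraction of the dotted edge at the first tree, since all other contractions leave that tree a single leaf. This contraction takes the tree at the adjacent vertex, roots it at the end of the dotted edge, and makes it the first tree of the hub. An unrooted tree with at least three leaves, one of them distinguished, is the same thing as a rooted tree with at least two leaves. Hence $A'\to A''$ is bijective. The quotient complex by $A$ is therefore acyclic, and the inclusion of $A$ is a quasi-isomorphism.

The complex $A$ is a direct sum over the number $j\in\{2,\dots,r\}$ of the tree on which the distinguished dotted edge ends. Direct this edge away from the first tree. Then erase it together with the first tree, and call its other end $*$. By (\ref{der}) the $j$-th tree becomes an element of $\Ass$.

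The erased edge is never contracted, so nothing is ever substituted into $*$. This identification therefore commutes with the differentials. It lowers the weight by one, and it does not affect which vertices are connected to the hub.
\end{proof}

\subsubsection{\bf Proposition}\label{conc} {\em For all $n,r\geq0$ the homology of $\LG^c_n(\Lie^{\ot r})$ is concentrated in degree $0$. The same is true of $\LG^c_n(\wedge^r\Lie)$.}

\begin{proof}
The first claim is clear for $r=0$. For $r\geq1$ we use Lemma \ref{remove} and induction on $n$. If $n=0$, the complex is acyclic. If $n\geq1$, then by (\ref{pbw}) each module on the left hand side of the Lemma is a direct sum of direct summands of tensor powers of $\Lie$. So the induction hypothesis applies to it. The second claim follows because $\wedge^r\Lie$ is a direct summand of $\Lie^{\ot r}$.
\end{proof}

\subsection{The complex $\sB_n$}
Define
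$$
\sB_{n,r}:=H_0\big(\LG^c_n(\wedge^r\Lie)\big).
$$
This space is spanned by graphs with no vertices, that is, by skew-symmetric $r$-tuples of rooted trees whose $2n$ leaves are paired by dotted edges. The relations are antisymmetry, IHX, and the boundaries of graphs with one vertex. It vanishes for $r>2n$. The maps in (\ref{CE}) induce a differential $\sB_{n,r}\to\sB_{n,r-1}$, which brackets two of the trees in all possible ways.

\subsubsection{\bf Proposition}\label{model} {\em For $n\geq1$ one has $H_r(\sB_n)\cong H^{2n-r}(\Aut(F_n))$.}

\begin{proof}
Consider the finite dimensional double complex $\bigoplus_{r\geq1}\LG^c_n(\wedge^r\Lie)$, with the graph differential and the differential induced by (\ref{CE}). Give a graph with $k$ vertices and $r$ trees the total degree $k+r$. By Proposition \ref{conc}, the total homology is that of $\sB_n$.

On the other hand, the degree $k$ part of $\LG^c_n(M)$ has the form $\bigoplus_sM(s)\ot_{\bS_s}W_s$, with $\bS_s$-modules $W_s$ independent of $M$. It is thus an exact functor of $M$. By (\ref{CE}), the total homology in degree $r$ is $H_{r-1}(\LG^c_n(I))$. Now apply Theorem \ref{ckv}.
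\end{proof}

\section{\bf The dimensions of the reduced complex}

\subsection{Dimensions as Euler characteristics}
Fix a real number $z\geq0$ and put
$$
B_n(z):=\sum_{r\geq0}z^r\dim\sB_{n,r},\qquad
Z_z(t):=\sum_{n,r\geq0}z^r\,t^{2n}\sum_k(-1)^k\dim\LG_n(\wedge^r\Lie)_k .
$$
Then $B_0(z)=1$, and $Z_0$ is the Euler characteristic series of $\LG(\mathbf 1)$, with constant term $1$. Proposition \ref{conc} and (\ref{split}) give
\begin{equation}\label{ZB}
Z_z(t)=Z_0(t)\sum_{n\geq0}B_n(z)\,t^{2n}.
\end{equation}

\subsection{A Gaussian formula}
Write characters of Schur functors as polynomials in the power sums $p_1,p_2,\dots$. For a polynomial Schur functor $F$, the dimension of $F(V)_{\mathrm{Sp}(V)}$ is the Haar integral of $\ch F$ over the compact symplectic group, with $p_k=\mathrm{tr}\,g^k$. When $\dim V$ is large compared with the degree of $F$, this integral equals $\E[\ch F]$, where
\begin{equation}\label{gauss}
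p_k=\sqrt k\,\xi_k-\eta_k .
\end{equation}
Here the $\xi_k$ are independent standard normal variables, and $\eta_k$ is $1$ for even $k$ and $0$ for odd $k$ \cite{DS,DE}.

Put $q_k=t^kp_k$ and $\lambda(u)=-\log(1-u)$. For a Schur functor $F$, let $F^{(k)}$ be the result of replacing each $p_i$ in $\ch F$ by $q_{ik}$. Witt's formula and (\ref{hseq}) give
\begin{equation}\label{chars}
L^{(k)}=\sum_{d\geq1}\frac{\mu(d)}d\,\lambda(q_{kd}),\qquad
\fh^{(k)}=q_k-(1-q_k)L^{(k)}-\frac{q_k^2+q_{2k}}2 ,
\end{equation}
where $\mu$ is the M\"obius function. Twice the weight of a graph is the number of its leaves minus twice the number of its vertices. The usual formula for characters of exterior powers therefore yields
\begin{equation}\label{Z}
Z_z(t)=\E\left[\exp\left(\sum_{k\geq1}\frac{(-1)^{k-1}z^k}{k}\,L^{(k)}-\sum_{k\geq1}\frac{\fh^{(k)}}{k\,t^{2k}}\right)\right].
\end{equation}
Since $\fh^{(k)}$ is divisible by $t^{3k}$, the exponential is a power series in $t$ with polynomial coefficients. The expectation is taken coefficientwise.

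\subsection{Separating the first variable}\label{sep}
Define
$$
S(u):=u+(1-u)\log(1-u)=\frac{u^2}2+\frac{u^3}6+\cdots,\qquad
X:=\sum_{d\geq2}\frac{\mu(d)}d\,\lambda(q_d),\qquad X_0:=X+\frac{q_2}2 .
$$
The series $X_0$ is divisible by $t^3$. By (\ref{chars}),
$$
L^{(1)}=\lambda(q_1)+X,\qquad \fh^{(1)}=S(q_1)-\frac{q_1^2}2+q_1X-X_0 .
$$
The exponent in (\ref{Z}) is thus
$$
z\lambda(q_1)-\frac{S(q_1)-q_1^2/2}{t^2}-\frac{q_1X}{t^2}+Y,
$$
where
$$
Y:=\frac{X_0}{t^2}+zX+\sum_{k\geq2}\frac{(-1)^{k-1}z^k}k\,L^{(k)}-\sum_{k\geq2}\frac{\fh^{(k)}}{k\,t^{2k}} .
$$
Neither $X$ nor $Y$ involves $p_1$. Expanding $\exp(-q_1X/t^2)$ and using independence, we obtain
\begin{equation}\label{IJ}
Z_z=\sum_{j\geq0}I_jJ_j,
\end{equation}
with
$$
I_j:=\E\Big[q_1^j(1-q_1)^{-z}e^{-(S(q_1)-q_1^2/2)/t^2}\Big],\qquad
J_j:=\frac1{j!}\,\E\Big[(-X/t^2)^j\,e^Y\Big].
$$
The series $I_j$ is divisible by $t^j$, so (\ref{IJ}) converges formally. Both $I_j$ and $J_j$ are even in $t$, because $p_k$ has vanishing odd moments when $k$ is odd.

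The cancellations that matter all occur in $I_j$. For $J_j$ a bound by absolute values will suffice.

\section{\bf Estimates}

Throughout this section $z=0$ or $z\geq1$, and $C$ denotes constants depending only on $z$. For $n\geq0$ write $\nu=n+3$ and put
$$
\rho_0(n):=1,\qquad\rho_1(n):=\log\nu,\qquad\rho_z(n):=(\nu\log\nu)^{z-1}\quad(z>1).
$$
Each $\rho_z$ is nondecreasing and at least $1$.

\subsection{The first variable}

\subsubsection{\bf Lemma}\label{LI} {\em For $j\geq0$ and $0\leq a\leq n$ one has $\big|[t^{2a}]I_j\big|\leq C\,4^j\,\Gamma_a\,\rho_z(n)$.}

\begin{proof}
Let $f(u)=u^j(1-u)^{-z}$. The series $I_j$ is the Laplace expansion, as $t\to0^+$, of
$$
\frac1{\sqrt{2\pi}\,t}\int_{-1/2}^{1/2}f(u)\,e^{-S(u)/t^2}\,du .
$$
Change the variable to $w=\sqrt{2S(u)}=u+\cdots$ and take Gaussian moments in $w$. This gives
$$
[t^{2a}]I_j=(2a-1)!!\ \operatorname{Res}_{u=0}\frac{f(u)\,du}{w^{2a+1}} .
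$$
Now substitute $u=1-e^{-y}$. Then $S=1-(1+y)e^{-y}$ is entire in $y$, and $f(u)\,du=u^je^{(z-1)y}dy$. Define $R$ by $e^R=20\nu\log\nu$, and consider the rectangle
$$
D=\{y=x+is:\ -1\leq x\leq R,\ |s|\leq\pi\}.
$$

{\em The only zero of $S$ in $D$ is $y=0$.} A zero satisfies $e^y=1+y$. For $s=0$ this forces $x=0$. For $s=\pm\pi$ the imaginary parts disagree. For $0<|s|<\pi$ it gives $e^x=s/\sin s$ and
$$
s\cot s=1+\log(s/\sin s),
$$
which is impossible, since the left side is less than $1$ and the right side is greater than $1$. Hence $2S/y^2$ has a holomorphic square root near $D$. So $w$ is holomorphic there and vanishes only at $0$, and the residue is an integral over $\partial D$.

{\em On $\partial D$ one has $|S|\geq1-1/\nu$.} On the horizontal sides,
$$
\operatorname{Re}S=1+(1+x)e^{-x}\geq1 .
$$
On the left side $S=1-ies\,e^{-is}$, so
$$
|S|^2=1-2es\sin s+e^2s^2\geq1+e(e-2)s^2\geq1 .
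$$
On the right side,
$$
|S|\geq1-(R+1+\pi)e^{-R}\geq1-1/\nu,
$$
because $R+1+\pi\leq 8+2\log\nu\leq20\log\nu$.

Since $a<\nu$, it follows that $|S|^{-a-1/2}$ is bounded on $\partial D$ by an absolute constant. Moreover $|u|\leq1+e<4$ on $D$, and $(2a-1)!!\,2^{-a-1/2}=\Gamma_a/\sqrt{2\pi}$. Hence
$$
\big|[t^{2a}]I_j\big|\leq C\,4^j\,\Gamma_a\int_{\partial D}e^{(z-1)x}\,|dy| .
$$
The last integral is $O(1)$ for $z=0$, is $O(R)$ for $z=1$, and is $O(e^{(z-1)R})$ for $z>1$. In each case it is at most $C\rho_z(n)$.
\end{proof}

\subsection{The remaining variables}

\subsubsection{\bf Lemma}\label{LJ} {\em For $b\geq0$ one has $\sum_{j\geq0}4^j\,\big|[t^{2b}]J_j\big|\leq C^{b+1}\,b^{b/2}$, where $0^0=1$.}

\begin{proof}
For a series $F$ in $t,p_2,p_3,\dots$, let $\overline F$ be the series obtained by replacing every coefficient by its absolute value. Recall that $X/t^2=-p_2/2+X_0/t^2$. Thus
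$$
\sum_j\frac{4^j}{j!}\,\overline{(X/t^2)^je^Y}
$$
is majorized, coefficient by coefficient, by $e^{2p_2}e^P$, where
$$
P:=\frac{5\overline{X_0}}{t^2}+z\overline X+\sum_{k\geq2}\frac{z^k}k\,\overline{L^{(k)}}+\sum_{k\geq2}\frac{\overline{\fh^{(k)}}}{k\,t^{2k}} .
$$
The series $P$ is divisible by $t$, so $P_b:=[t^{2b}]e^P$ is a polynomial in $p_2,p_3,\dots$ with nonnegative coefficients. The variable $e^{2|p_2|}$ is square integrable. By the Cauchy--Schwarz inequality, the sum in the Lemma is at most
$$
C\,\big\|P_b(|p_2|,|p_3|,\dots)\big\|_2 .
$$
As $P_0=1$, we may assume $b\geq1$.

{\em Step 1: replacing the random variables by numbers.} We claim that a monomial of $P$ of degree $\ell$ in $t$ has at most $3\ell/2$ factors $p_i$.
\begin{itemize}
\item In $\overline{X_0}/t^2$ the monomials are $q_d^i/t^2$ with $d\geq2$ and $di\geq3$. Here $\ell=di-2\geq1$, so $i\leq(\ell+2)/2\leq3\ell/2$.
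\item In $\overline{\fh^{(k)}}/t^{2k}$, a monomial coming from trees with $m\geq3$ leaves has $\ell=k(m-2)\geq2(m-2)$. It has at most $m\leq3(m-2)$ factors.
\item In the remaining terms every factor contributes at least $2$ to $\ell$.
\end{itemize}
So each monomial of $P_b$ has at most $3b$ factors. By (\ref{gauss}),
$$
\|p_k\|_{6b}\leq\sqrt{6kb}+1\leq x_k,\qquad\text{where } x_k:=4\sqrt{kb}.
$$
The inequalities of Minkowski and H\"older now give
$$
\big\|P_b(|p_2|,|p_3|,\dots)\big\|_2\leq P_b(x_2,x_3,\dots).
$$

{\em Step 2: evaluating the majorant.} Put $\epsilon=1/(20(z+1))$ and $\tau=\epsilon\, b^{-1/4}$. Evaluate $P$ at $t=\tau$ and $p_k=x_k$. Then $q_k$ takes the value $Q_k=\tau^kx_k$, and for $k\geq2$, $d\geq1$,
$$
Q_k\leq4\sqrt k\,\epsilon^k\leq\tfrac12,\qquad Q_{kd}\leq Q_k^{\,d}.
$$
By Witt's formula, the absolute values of the coefficients of $\ch L_m$ add up to at most $1$. By (\ref{hseq}), those of the part of $\ch\fh$ with $m$ leaves add up to at most $2$. Therefore
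$$
\overline{L^{(k)}}\leq2Q_k,\qquad\overline{\fh^{(k)}}\leq4Q_k^3,\qquad
\overline{X_0}\leq\overline X\leq\sum_{d\geq2}Q_d\leq C .
$$
Since $z\epsilon<1/20$, the sum $\sum_{k\geq 2}z^kQ_k$ is bounded. We conclude that
$$
P\leq C\tau^{-2}+C+256\,b^{3/2}\sum_{k\geq2}\sqrt k\,\tau^k\leq Cb .
$$
All coefficients of $e^P$ are nonnegative, so
$$
P_b(x_2,x_3,\dots)\leq e^{Cb}\,\tau^{-2b}=(e^C/\epsilon^2)^b\,b^{b/2}.
$$
The Lemma follows.
\end{proof}

\subsection{Proof of Main Theorem 1}
The statement about homology is Proposition \ref{model}. It remains to bound $B_n(z)$.

Write $Z_{z,n}=[t^{2n}]Z_z$. By (\ref{IJ}) and Lemmas \ref{LI} and \ref{LJ},
$$
|Z_{z,n}|\leq C\rho_z(n)\sum_{b=0}^n\Gamma_{n-b}\,C^{b}\,b^{b/2}.
$$
We have $\Gamma_n/\Gamma_{n-b}\geq\prod_{i=0}^{b-1}(i+\frac12)\geq b!/2^b$, and the series $\sum_b(2C)^bb^{b/2}/b!$ converges. Hence
\begin{equation}\label{Zbound}
|Z_{z,n}|\leq C\,\Gamma_n\,\rho_z(n),\qquad\text{and in particular}\qquad|Z_{0,n}|\leq C\,\Gamma_n .
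\end{equation}

Now let $z\geq1$. For $n\geq1$, equation (\ref{ZB}) reads
$$
B_n(z)=Z_{z,n}-Z_{0,n}-\sum_{i=1}^{n-1}Z_{0,i}\,B_{n-i}(z).
$$
The Gamma function is log-convex, so $\Gamma_i\Gamma_{n-i}\leq\Gamma_2\Gamma_{n-2}$ for $2\leq i\leq n-2$. This implies
$$
\sum_{i=1}^{n-1}\Gamma_i\Gamma_{n-i}\leq C\,\Gamma_n/n .
$$
Put $\beta_n=B_n(z)/(\Gamma_n\rho_z(n))$. By (\ref{Zbound}) and the monotonicity of $\rho_z$,
$$
\beta_n\leq C+\frac Cn\,\max_{m<n}\beta_m .
$$
Since $C/n\leq1/2$ for large $n$, the sequence $\beta_n$ is bounded. Thus $B_n(z)\leq C\,\Gamma_n\,\rho_z(n)$. By Stirling's formula, the cases $z=1$ and $z>1$ are the two inequalities of the theorem. \hfill$\square$

\subsection{Proof of Main Theorem 2}
The first inequality follows from (\ref{BV}), and the second is Theorem \ref{kaw}. The third follows from Main Theorem 1, because the homology of a complex is no larger than the complex. \hfill$\square$

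\subsection{Proof of Main Theorem 3}
By Theorem \ref{kaw} it is enough to prove the displayed inequality for $G_n=\Aut(F_n)$. Apply Main Theorem 1 with $z=K$:
$$
\sum_{j\leq2n-K\log n}\dim H^j(\Aut(F_n))
\leq\sum_{r\geq K\log n}\dim\sB_{n,r}
\leq K^{-K\log n}\,C_K\,(n/e)^n(n\log n)^{K-1}.
$$
By (\ref{BV}), $(n/e)^n\leq 2(n\log n)^2|\chi_n|$ for large $n$. This gives the inequality.

For $K=4$ the exponent of $n$ is $5-4\log4<-0.54$. So for large $n$ the cohomology in degrees $j\leq2n-4\log n$ has dimension at most $n^{-1/2}|\chi_n|$. Since $\dim H^\bu(G_n)\geq|\chi_n|$, this proves (i).

For large $n$ the number $\chi_n$ is negative, so the odd Betti numbers of $\Out(F_n)$ add up to at least $|\chi_n|$. Those in degrees $2n-4\log n<j\leq2n-3$ then add up to at least $(1-n^{-1/2})|\chi_n|$. There are fewer than $2\log n$ such odd degrees, and (ii) follows. \hfill$\square$

\end{document}
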